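\documentclass[10pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bV}{\mathbf{V}}
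\newcommand{\bW}{\mathbf{W}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\title[Fibre products of elliptic surfaces]{On higher Chow groups of fibre products of elliptic surfaces over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given two elliptic curves over a global field of positive characteristic, we prove Parshin's conjecture and the equality of rational and numerical equivalence for the threefolds dominated by their product. It follows that the Albanese kernel of any product of elliptic curves over such a field is torsion.
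\end{abstract}
\maketitle

\section{Introduction}

Let $\F_q$ be a finite field and let $p$ be its characteristic. For a smooth scheme $X$ over $\F_q$, we write $H^i_M(X,\Q(m))=\CH^m(X,2m-i)\otimes\Q$ for the motivic cohomology defined by Bloch's cycle complex \cite{Bloch}. Suppose that $X$ is projective. Parshin's conjecture says that these groups vanish for $i\ne 2m$. By Beilinson's conjecture we mean the statement that rational and numerical equivalence agree on $\CH^*(X)\otimes\Q$.

Let $k$ be the function field of a smooth projective geometrically connected curve $C$ over $\F_q$. A curve over $k$ is isotrivial if, over $\ol k$, it comes from $\ol\F_q$. For a smooth projective geometrically connected variety $S$ over a field, let $T(S)$ be the kernel of the Albanese map on zero-cycle classes of degree zero. Bloch and Beilinson conjectured that $T(S)$ is torsion when the field is global. We prove the following two theorems.

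\begin{thm}\label{thm:main}
Let $X_1$ and $X_2$ be smooth projective geometrically connected curves over $k$, each of which is of genus one or isotrivial. Let $X$ be a connected smooth projective threefold over a finite field whose function field embeds in that of $X_1\times_kX_2$. Then Parshin's conjecture and Beilinson's conjecture hold for $X$, and the groups $\CH^m(X)$ are finitely generated.
\end{thm}

\begin{thm}\label{thm:zero}
\begin{enumerate}
\item Let $S$ be a smooth projective geometrically connected surface over $k$ which, over $\ol k$, is rationally dominated by a product $X_1\times X_2$ as above. Then $\CH_0(S)$ is finitely generated and $T(S)$ is finite.
\item Let $A$ be an abelian variety over $k$ which, over $\ol k$, is isogenous to the product of any number of elliptic curves and an abelian variety defined over $\ol\F_q$. Then $T(A)$ is torsion and $T(A_{\ol k})=0$.
\end{enumerate}
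\end{thm}

Theorem~\ref{thm:main} applies to every smooth projective model of the fibre product of two elliptic surfaces. Theorem~\ref{thm:zero}(1) applies to the product of any two elliptic curves over $k$ and to its Kummer surface. There is no condition on the ranks, on the reduction, or on $p$, and the Tate conjecture for $X$ is not assumed.

Parshin's conjecture for curves is a theorem of Harder \cite{Harder}. The work of Soul\'e \cite{Soule}, Geisser \cite{Geisser} and Kahn \cite{Kahn1} gives both conjectures for varieties with motives of abelian type that satisfy the Tate conjecture. Kahn \cite{Kahn2} proved that $T(S)$ is finite for constant surfaces of abelian type over $k$. Other special cases over function fields are treated by Schoen \cite{Schoen} and Broe \cite{Broe1,Broe2}. To our knowledge, neither theorem was known for a general pair of non-isotrivial elliptic curves, and this case is the main subject of the paper.

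Kondo and Yasuda \cite{KY} computed the Borel--Moore motivic homology groups $H^\BM_{-1}(X,\Z(j))$ for $j=-1,-2$, and for all $j\le-1$ under Parshin's conjecture. Corollary~\ref{cor:BM} gives their conclusion unconditionally for the threefolds above. We do not obtain Parshin's conjecture for arbitrary varieties, and our method says nothing over number fields, for which we refer to \cite{GL}.

As in \cite{Soule}, everything follows from a polynomial equation for Frobenius modulo rational equivalence. We do not know that the motive of $X$ is finite dimensional, so we construct the equation directly on a product of two Drinfeld modular curves (Proposition~\ref{prop:relation}). Its coefficients are those of the Rankin--Selberg $L$-function. It is obtained as the trace of a correspondence on a motive which we show to be zero (Proposition~\ref{prop:vanish}).

Several ideas are borrowed. Reading a relation for Frobenius as a Cayley--Hamilton identity is modelled on V.~Lafforgue's proof of the Eichler--Shimura relations \cite{Lafforgue}. The production of cycles on moduli of shtukas as traces is due to Feng, Yun and Zhang, and to Feng and Khan for motives \cite{FK}. Proposition~\ref{prop:vanish} is related to the vanishing conjecture of \cite{FGV}. Its proof is a geometric form of the circle method for the equation $\det g_1=\det g_2$, and is inspired by Lysenko's geometric Rankin--Selberg method \cite{Lysenko}. Getz \cite{Getz} studied a summation formula for the same equation.

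\section{Motives and traces}

Put $\Lambda=\Q(\mu_p)$. We fix a nontrivial character $\psi:\F_q\to\Lambda^\times$, a prime $\ell\neq p$, and an embedding $\Lambda\subset\ol\Q_\ell$. Schemes are separated and of finite type over $\F_q$ or over an algebraically closed extension of it. We write $F$ for the $q$-th power Frobenius morphism of an $\F_q$-scheme.

Let $\DM(Z)$ be the category of constructible Beilinson motives on $Z$ with coefficients in $\Lambda$, and put $A\langle n\rangle=A(n)[2n]$. These categories carry the six operations, the $\ell$-adic realization commutes with them, and an object is zero if it is zero at every geometric point \cite{CD1,CD2}. We write $\int_ZA$ for the direct image with compact support to the base field.

We use the Chow weight structure \cite{Hebert,Bondarko}. The functors $f^*$ and $f_!$ preserve weights $\le0$, and $f_*$ and $f^!$ preserve weights $\ge0$. On a smooth scheme $\Lambda\langle n\rangle$ has weight $0$. An object $B$ has weights $\ge0$ if and only if $\Hom(A,B[1])=0$ for all $A$ of weights $\le0$.

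\begin{lem}\label{lem:extend}
If $A$ has weights $\le0$ and $B$ has weights $\ge0$, then every morphism $A\to B$ defined on an open subset of $Z$ extends to $Z$.
\end{lem}
\begin{proof}
Let $i$ be the immersion of the complement. The obstruction lies in $\Hom(i^*A,i^!B[1])=0$.
\end{proof}

Let $\cL_\psi\in\DM(\A^1)$ be the $\psi$-component of the direct image of $\Lambda$ by $x\mapsto x^q-x$, and let $\cL_\psi(f)$ be its pullback by a function $f$. Translations act trivially on the motive of the affine line. Hence, if $f$ is a nonconstant affine-linear function on an affine space $Z$, then
\begin{equation}\label{eq:orth}
\int_Z\cL_\psi(f)=0.
\end{equation}
For a vector bundle $\bW$ with dual $\bW^*$, the Fourier transform $\DM(\bW^*)\to\DM(\bW)$ is defined by pulling back to the product, tensoring with $\cL_\psi$ of the pairing, and taking the direct image with compact support.

\begin{lem}\label{lem:FT}
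The Fourier transform preserves motives of weight $0$.
\end{lem}
\begin{proof}
It preserves weights $\le0$. The usual proof of Fourier inversion uses only base change and \eqref{eq:orth}. So the transform is an equivalence whose inverse, up to a twist $\langle n\rangle$, is the transform for $\psi^{-1}$. The inverse therefore also preserves weights $\le0$. By orthogonality both preserve weights $\ge0$.
\end{proof}

Let $Z$ be equidimensional, and let $\pi:\wt Z\to Z$ be a proper surjection from a smooth scheme of pure dimension $\dim Z$. We call $\pi$ small if it is finite \'etale over a dense open subset, and the part of $\wt Z\times_Z\wt Z$ over the complement has dimension less than $\dim Z$. An \emph{intersection motive} on $Z$ is a direct summand of such a $\pi_*\Lambda$, together with an isomorphism with $\Lambda$ on a dense open subset. It has weight $0$, and its realization is the intersection complex of $Z$, normalized to be generically in degree $0$. Its pullback by a smooth morphism of constant relative dimension is again an intersection motive.

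\begin{lem}\label{lem:IC}
Let $\cF$ be an intersection motive on $Z$, and let $i:Z\to Z'$ be a closed immersion. Suppose that $\cR\in\DM(Z')$ has weight $0$ and is isomorphic to $i_*\cF$ on an open subset that meets $Z$ in a dense subset. Then $i_*\cF$ is a direct summand of $\cR$. Any two intersection motives on $Z$ are canonically isomorphic.
\end{lem}
\begin{proof}
We have $\End(\pi_*\Lambda)=\CH_{\dim Z}(\wt Z\times_Z\wt Z)\otimes\Lambda$. By smallness this ring is unchanged on restriction to a dense open subset of $Z$. Extend the given isomorphism and its inverse by Lemma~\ref{lem:extend}. The composite $i_*\cF\to\cR\to i_*\cF$ is generically the identity, so it is the identity. The last claim follows by applying this in both directions.
\end{proof}

From now on $r$ is $1$ or $2$. Let $\Coh^d$ be the stack of torsion sheaves of length $d$ on $C$, and let $\wt{\Coh}{}^d$ classify such sheaves with a complete flag. Let $\cZ_d$ be the fibre product of $r$ copies of $\Coh^d$ over the symmetric power $C^{(d)}$. Let $\wt\cZ_d$ be the fibre product of $r$ copies of $\wt{\Coh}{}^d$ over $C^d$; it is smooth over $C^d$.

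\'Etale locally, $\wt{\Coh}{}^d\to\Coh^d$ is Grothendieck's simultaneous resolution for $\mathfrak{gl}_d$, modulo conjugation \cite{Laumon}. By the dimension formula for Steinberg varieties, the part of $\wt\cZ_d\times_{\cZ_d}\wt\cZ_d$ over the divisors with $e$ distinct points has dimension $e-rd$. Thus, for an equidimensional scheme $Z$ smooth over $\cZ_d$, the base change $\pi:\wt Z\to Z$ is small. It is an $S_d$-torsor over the locus of reduced divisors. Hence $S_d$ acts on $\pi_*\Lambda$, and the invariant part is an intersection motive $\cF_Z$.

\begin{lem}\label{lem:pull}
Let $Z\to\cZ_{d+n}$ and $Z'\to\cZ_d$ be smooth, where $Z'$ may be defined over a larger field, and let $g:Z'\to Z$ be a morphism. Let $N$ be a reduced divisor of degree $n\ge0$. Suppose that the sheaves classified by $Z'$ are supported away from $N$, and that those classified by $g$ are obtained from them by adding line bundles on $N\times Z'$. Then $g^*\cF_Z\cong\cF_{Z'}$.
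\end{lem}
\begin{proof}
The scheme $Z'\times_Z\wt Z$ is a disjoint union of copies of $\wt Z'$. By proper base change $g^*\cF_Z$ is an intersection motive. Apply Lemma~\ref{lem:IC}.
\end{proof}

Let $\varphi$ be the function on $\cZ_d(\F_q)$ given by the trace of geometric Frobenius on the intersection complex. It is a product of local factors over the places of $k$. It equals $1$ when the first sheaf is cyclic, since $\cZ_d$ is smooth at such a point. For a place $v$, let $\varphi_{v,e}$ be the function on $\GL_2(k_v)^r$ whose value is $\varphi((\mathrm{Coker}\,g_i)_i)$ if all the $g_i$ are integral with determinant of valuation $e$, and is $0$ otherwise.

Under the geometric Satake equivalence \cite{MV}, the direct image from $\wt\cZ_e$ gives the $e$-th tensor power of the exterior product of $r$ standard representations, and $S_e$ acts by the commutativity constraint. So $\varphi_{v,e}$ corresponds to the $e$-th symmetric power (compare \cite{BNS}). Explicitly, let $\pi_{i,v}$ be unramified with trivial central character and Hecke eigenvalue $\alpha_i+\beta_i$, where $\alpha_i\beta_i=q^{\deg v}$. Then $\sum_e\varphi_{v,e}z^e$ acts on the spherical vector of $\bigotimes_i\pi_{i,v}$ by
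\begin{equation}\label{eq:satake}
\det\Bigl(1-z\bigotimes_{i=1}^r\diag(\alpha_i,\beta_i)\Bigr)^{-1}.
\end{equation}

Let $(c_1,c_2):\cC\to M\times M$ be a correspondence, with scheme of fixed points $\Fix$. A morphism $u:c_1^*\cK\langle n\rangle\to c_2^!\cK$, where $\cK\in\DM(M)$, has a trace in $\CH_n(\Fix)\otimes\Lambda$. It is induced by the evaluation of $\cK$ against its Verdier dual, as in \cite[1.2.2]{Var2}, and so it commutes with the realization. It also commutes with pushforward by proper morphisms of correspondences \cite[\S6.2]{FK} (see also \cite[Theorem 3.2.18]{Cisinski}).

\begin{lem}\label{lem:local}
Suppose that the data are defined over $\F_q$, that $c_1=F\circ c^+$ and $c_2=c^-$, and that $\dim\Fix\le n$. Let $\Gamma$ be an $n$-dimensional component of $\Fix$, and let $\beta\in\Gamma(\ol\F_q)$ be a general point.
\begin{enumerate}
\item Let $Z\subset M$ be a closed subscheme with $\cK|_Z=0$ and $(c^+)^{-1}Z=(c^-)^{-1}Z$. If $c^-(\beta)\in Z$, then the coefficient of $\Gamma$ in the trace of $u$ is $0$.
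\item Suppose that $c^-$ is smooth of relative dimension $n$ at $\beta$, so that near $\beta$ we may view $u$ as a morphism $c_1^*\cK\to c_2^*\cK$. Then $\Fix$ is smooth at $\beta$, and the coefficient of $\Gamma$ is the trace of $u$ on the $\ell$-adic stalk at $\beta$.
\end{enumerate}
\end{lem}
\begin{proof}
We pass to the realization over $\ol\F_q$. Choose a map $\chi$ from a neighbourhood of $\beta$ in $\cC$ to $\A^n$ which sends $\beta$ to $0$ and is \'etale on $\Gamma_{\mathrm{red}}$. The cup product with the pullback of the class of the origin turns $u$ into a cohomological correspondence of degree zero on $\cC_0=\chi^{-1}(0)$. The trace is linear over cohomology with supports. Hence the coefficient of $\Gamma$ is the local term of this correspondence at its isolated fixed point $\beta$.

We use Varshavsky's theorem \cite[Theorem 2.1.3]{Var2} in the following form. Let $I$ be the ideal of a closed subscheme $Z$ containing $c_2(\beta)$, and suppose that $c_1^*I\subset(c_2^*I)^2$ near $\beta$. Then the local term at $\beta$ equals that of the restriction of the correspondence to $Z$.

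In (1) the hypothesis holds because $F^*I\subset I^q$. In (2), the differential of $c_1$ is zero, so the tangent space of $\Fix$ at $\beta$ is the kernel of $dc^-$, which has dimension $n$. Thus $\Fix$ is smooth at $\beta$ and $c^-:\cC_0\to M$ is \'etale there. We then take for $Z$ the reduced point $c^-(\beta)$.
\end{proof}

\section{A vanishing theorem}

Fix a rational point $x_0\in C$, and let $\omega$ be the canonical bundle of $C$. We define a motive $\Phi$ on the space of $2\times2$ matrices $g=(g_{ij})$ by extending by zero from an affine subspace:
\[
\Phi=\begin{cases}
\cL_\psi(g_{12})\ \text{ on }\{g_{11}=g_{22}=1,\ g_{21}=0\}, & r=1,\\
\cL_\psi(g_{12}+g_{21})\ \text{ on }\{g_{11}=1\}, & r=2.
\end{cases}
\]
A bundle $\cE$ of rank two is called $\kappa$-bounded if its line subbundles have degree at most $\frac12\deg\cE+\kappa$. For bundles $\cE'_1,\dots,\cE'_r$ of rank two, let $\Quot^d(\cE')$ be the fibre product over $C^{(d)}$ of their schemes of quotients of length $d$. It is smooth over $\cZ_d$. It is irreducible, being the image of an iterated $(\mathbb P^1)^r$-bundle over $C^d$.

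\begin{prop}\label{prop:vanish}
For every $\kappa$ there is an integer $n$ with the following property. Let $\fm$ be a reduced divisor of degree at least $n$ on $C\setminus\{x_0\}$, and let $d$ be large enough in terms of $\kappa$ and $\deg\fm$. Over an algebraically closed field, let $\cE_i$ and $\cE_i'$ $(1\le i\le r)$ be $\kappa$-bounded bundles with $\deg\cE_i'-\deg\cE_i=d$. Fix bases of the fibres of $\cE_1$ and $\cE_1'$ at $x_0$, and isomorphisms $\sigma_i:\cE_i|_\fm\to\cE_i'|_\fm$.

Let $M$ be the scheme of tuples of maps $s_i:\cE_i\to\cE_i'$ such that $s_i|_\fm=\sigma_i$ and all the $\det s_i$ have the same divisor. Pull back $\cF=\cF_{\Quot^d(\cE')}$ to $M$, and pull back $\Phi$ by the matrix $s_1(x_0)$. Then $\int_M\cF\otimes\Phi=0$.
\end{prop}

If $r=1$, then $\cF=\Lambda$, and $M$ is an affine space which maps onto the space of matrices. The claim follows from \eqref{eq:orth}. For the rest of the section we assume that $r=2$ and $M\ne\emptyset$. The $\sigma_i$ then determine an isomorphism $\iota$ between the two bundles $\det\cE_i'\otimes\det\cE_i^{-1}$, and $M$ is defined by $\iota(\det s_1)=\det s_2$.

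We write $O(1)$ for a quantity bounded in terms of $C$ and $\kappa$. Each of the four bundles is an extension of line bundles whose degrees differ by $O(1)$. Choose such extensions
\[
0\to A_i^0\to\cE_i'\to A_i'\to0,
\]
with the fibre of $A_1^0$ at $x_0$ spanned by the second basis vector. This is possible because a twist of $\cE_1'$ of bounded degree is globally generated. Take a divisor $N\le\fm$ of degree $n$, put $A_i=A_i^0(N)$, and let $\cE_i''\supset\cE_i'$ be the pushout along $A_i^0\subset A_i$. For $n$ large the pushout splits, and we fix a splitting $\cE_i''=A_i\oplus A_i'$. Put
\[
W_i=\cE_i^\vee\otimes A_i,\qquad W=W_1\oplus W_2,\qquad L=\det\cE_1''\otimes\det\cE_1^{-1}.
\]
A pair of maps $s_i:\cE_i\to\cE_i''$ is the same as a section $v$ of $W$ together with a map $w=(w_1,w_2):W\to L$. The signs are chosen so that $\det s_1-\det s_2=w(v)$, where we use $\iota$ to compare the determinants.

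The degree of $L$ is $d+n$, and $W$ is filtered by line bundles of degree $d/2+n+O(1)$. We may therefore fix $n$, depending only on $C$ and $\kappa$, so that for large $d$
\begin{equation}\label{eq:pos}
\Hom(\textstyle\bigwedge^2W,\omega\otimes L)=0,\qquad H^1(W)=H^1(W^\vee\otimes L)=H^1(L)=0.
\end{equation}

We now let $(\cE_1,\cE_2,\iota)$ vary, keeping the $\cE_i''$ fixed. Choose a connected scheme $B$, smooth over the stack of such triples, on which \eqref{eq:pos} holds and which has a point $o$ above the given triple. Let $\bW\to B$ be the vector bundle with fibres $H^0(W)$. By Serre duality a point $\eta$ of $\bW^*$ is an extension
\[
0\to\omega\to\wt W_\eta\to W\to0,
\]
and this extension has no automorphisms. Let $\bW'\to B$ be the space of maps $w$ with $w_1\ne0$ and $w_2\ne0$.

Consider tuples consisting of a point $\eta$ of $\bW^*$, a bundle $\cG$ of rank two with an isomorphism $\det\cG\cong\omega\otimes L$, and a map $\rho:\wt W_\eta\to\cG$. Let $a:\omega\to\cG$ be the restriction of $\rho$. Then $a\wedge\rho$ defines a map $w:W\to L$. Let $\cQ$ be the space of the tuples for which $w\in\bW'$, and let
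\[
\nu:\cQ\to\bW'\times_B\bW^*
\]
send a tuple to $(w,\eta)$.

\begin{lem}\label{lem:Q}
The space $\cQ$ is a smooth scheme and $\nu$ is proper.
\end{lem}
\begin{proof}
On $\cQ$ the map $\rho$ is generically surjective. Consider the relative Quot scheme of subsheaves $\cG^\vee\subset\wt W_\eta^\vee$ of rank two whose determinant is fibrewise isomorphic to $(\omega\otimes L)^{-1}$. It is proper over $\bW^*$. The choice of an isomorphism on determinants is a $\mathbb G_m$-torsor over it, and $w$ is homogeneous of degree one on this torsor. The map $w$ never vanishes identically, for otherwise $\bigwedge^2\rho$ would factor through $\bigwedge^2W$, contrary to \eqref{eq:pos}. So the map from the torsor to the pairs $(w,\eta)$ with $w\ne0$ is a base change of a proper map to the projective bundle of $w$'s over $\bW^*$. Its restriction over $\bW'$ is $\nu$.

The scheme $\cQ$ is smooth over the stack of tuples $(\cE_1,\cE_2,\iota,\wt W,\cG,\rho)$, with $\det\cG\cong\omega\otimes L$ and $w_1,w_2\neq0$. The data other than $\rho$ form a torsor under a smooth group scheme on the curve. Let $\mathfrak h$ be its adjoint bundle. The obstructions to deforming a tuple lie in the second hypercohomology of the complex
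\[
\mathfrak h\longrightarrow\mathcal Hom(\wt W,\cG)
\]
placed in degrees $0$ and $1$. This group is zero if the map is generically surjective.

At the generic point, $\mathfrak{sl}(\cG)$ gives all variations of $a$, as $a\ne0$. The part $\mathcal Hom(W,\omega)$ of $\mathfrak h$ gives all variations of $\rho$ which vanish on $\omega$ and take values in the image of $a$. Finally $\mathfrak{sl}(\cE_i)$ gives all variations of $w_i$, as $w_i\ne0$. This proves the surjectivity.
\end{proof}

Let $\cR\in\DM(\bW'\times_B\bW)$ be the Fourier transform of $\nu_*\Lambda$. It has weight $0$ by Lemmas~\ref{lem:Q} and~\ref{lem:FT}. Let $\bV\subset\bW'\times_B\bW$ be the open subset where $s_1$ and $s_2$ are injective, and let $i:\cP\to\bV$ be the closed subscheme $w(v)=0$. The scheme $\cP$ is the pullback of $\Quot^{d+n}(\cE'')$ to $B$. Hence it is smooth over $\cZ_{d+n}$.

\begin{lem}\label{lem:summand}
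Up to a twist $\langle h\rangle$, the motive $i_*\cF_\cP$ is a direct summand of $\cR|_\bV$.
\end{lem}
\begin{proof}
Over the open subset where $w:W\to L$ is surjective, a point of $\cQ$ is a map $w$ together with an extension $\cG$ of $L$ by $\omega$. Its class is an element $\alpha\in H^0(L)^*$, and $\eta=w^*\alpha$. There $\cR$ is the direct image of $\cL_\psi(\alpha(w(v)))$ along the variable $\alpha$. By \eqref{eq:orth} it is a twist of the constant motive on $\{w(v)=0\}$.

On the irreducible scheme $\Quot^{d+n}(\cE'')$, the conditions that $w$ be surjective and that the divisor $D$ be reduced are open. They are satisfied by $\cE_i=A_i(-D)\oplus A_i'$ for reduced $D$. So they define a dense open subset of $\cP$, and Lemma~\ref{lem:IC} applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
Composition with $\cE_i'\subset\cE_i''$ embeds $M$ in the fibre $\cP_o$. Its image is defined by conditions on the restriction of $(v,w)$ to $2\fm$. By Lemma~\ref{lem:pull}, the motive $\cF$ on $M$ is the restriction of $\cF_\cP$. Since vanishing can be checked on geometric fibres, we may enlarge the field and fix the restriction $(v^0,w^0)$ of $(v,w)$ to $2\fm$. Every pair with this restriction lies in $\bV$. By Lemma~\ref{lem:summand}, it is enough to show that the integral of $\cR\otimes\Phi$ over these pairs vanishes.

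Choose a uniformizer $\varpi$ at $x_0$ and trivialize $\omega$ and $L$ near $x_0$. By the choice of $A_1^0$, there is a local basis $e_1,\dots,e_4$ of $W$ for which
\[
g_{11}=w(e_2)(x_0),\qquad g_{12}=-w(e_1)(x_0),\qquad g_{21}=\xi(v)+\gamma g_{11}.
\]
Here $g=s_1(x_0)$, the linear form $\xi(v)$ is the coefficient of $e_1$ in $v(x_0)$, and $\gamma$ is a constant. Thus we must show that
\[
\int\cL_\psi\bigl(\eta(v)+\xi(v)-w(e_1)(x_0)\bigr)=0,
\]
where the integral is over the points of $\cQ_o\times H^0(W)$ with $v|_{2\fm}=v^0$, $w|_{2\fm}=w^0$ and $w(e_2)(x_0)=1$.

Put $\fm'=2\fm+x_0$. For $d$ large we have
\begin{equation}\label{eq:pos2}
H^1(W(-\fm'))=0,\qquad \Hom(W(-\fm'),\omega^{2}(2\fm'))=0.
\end{equation}
We first integrate over $v$. By \eqref{eq:orth}, the result is supported on the locus $\eta=\theta-\xi$, where $\theta$ is a linear form on $H^0(W|_{2\fm})$. On this locus it is a twist of $\cL_\psi(\theta(v^0)-w(e_1)(x_0))$.

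Such an $\eta$ comes by Serre duality from a map $W\to\omega(\fm')/\omega$, and $\wt W_\eta$ is the corresponding fibre product inside $\omega(\fm')\oplus W$. At $x_0$ it has the basis
\[
(1,0),\quad(c\varpi^{-1},e_1),\quad(0,e_2),\quad(0,e_3),\quad(0,e_4),
\]
with a constant $c\ne0$. Thus $\rho$ is given by $a:\omega\to\cG$ and $\rho':W(-\fm')\to\cG$, subject to linear regularity conditions along $\fm'$, and $w=a\wedge\rho'$. At $x_0$ the sections $\rho'(e_2)$ and $\rho'(e_1)+c\varpi^{-1}a$ are regular. Since $a\wedge\rho'(e_2)=w(e_2)$ is a unit at $x_0$, the function $\rho'(e_1)\wedge\rho'(e_2)$ has a pole there. Hence $\rho'$ is generically surjective. By \eqref{eq:pos2} this gives $\Hom(\cG,\omega^2(2\fm'))=0$, that is,
\[
H^1(\cG\otimes\omega^{-1}(-2\fm'))=0.
\]

Now fix $(\theta,\cG,\rho')$. The admissible $a$ form an affine space, which we may assume nonempty, and $w(e_1)(x_0)$ is an affine-linear function on it. By the last vanishing there is a map $b:\omega\to\cG$ which vanishes on $4\fm$ and is congruent to $\varpi\rho'(e_2)$ modulo $\varpi^2$. Replacing $a$ by $a+b$ preserves the regularity conditions, the restriction $w|_{2\fm}$ and the value $w(e_2)(x_0)$. It changes $w(e_1)(x_0)$ by
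\[
\bigl(\varpi\rho'(e_2)\wedge\rho'(e_1)\bigr)(x_0)=c\,\bigl(a\wedge\rho'(e_2)\bigr)(x_0)=c\neq0.
\]
So the integral over $a$ vanishes by \eqref{eq:orth}. This completes the proof.
\end{proof}

\section{Frobenius on a product of Drinfeld modular curves}

Let $\infty_1,\dots,\infty_r$ be rational points of $C$ different from $x_0$. Let $\Sigma$ be a finite set of closed points containing them and $x_0$, and let $\fn_i$ be the reduced divisor $\Sigma\setminus\{\infty_i\}$. A \emph{chain} of type $i$ is an increasing sequence $(\cE_j)_{j\in\Z}$ of bundles of rank two, with a trivialization along $\fn_i$, such that
\[
\cE_{j+2}=\cE_j(\infty_i),\qquad \mathrm{length}(\cE_{j+1}/\cE_j)=1,\qquad H^0(\cE_{-1})=H^1(\cE_{-1})=0.
\]
These bundles are $\kappa$-bounded for some $\kappa$ depending only on $C$. We take $\Sigma$ to have more than $n+3$ points, with $n$ as in Proposition~\ref{prop:vanish}. We also take it so large that the chains of each type form a smooth quasi-projective scheme \cite[Proposition 3.2]{Var1}. Let $\cN$ be the product of these $r$ schemes. We often omit the index $i$, and write $\cE$ for a point of $\cN$.

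Fix a large integer $d$. Let $U\subset C$ be the complement of $\Sigma$ and of the points of degree at most $d+1$. Let $\cH$ be the scheme of tuples $(\cE^+,\cE^-,x,t)$, where $x\in U$ and $t_i:\cE^-_{i,\bullet}\to\cE^+_{i,\bullet+1}$ is an injection of chains, compatible with the trivializations, whose cokernels have length one and are supported at $x$. The two projections $h^\pm:\cH\to\cN$ are smooth of relative dimension $r+1$.

Let $Y\subset\cH$ be defined by $h^-=F\circ h^+$. Its points are $r$-tuples of elliptic sheaves with a common zero $x$. By Drinfeld's equivalence between elliptic sheaves and Drinfeld modules \cite{BS}, $Y$ is the fibre product over $U$ of the Drinfeld modular curves $Y_i$ of level $\fn_i$ relative to $\infty_i$. It is smooth of dimension $r+1$.

For $e\ge0$, let $\cM_e$ be the scheme of triples $(\cE,\cE',s)$, where $s_i:\cE_{i,\bullet}\to\cE'_{i,\bullet+e}$ are maps of chains with the following properties.
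\begin{enumerate}
\item[(a)] The map $s_i$ is an isomorphism at every point of $\Sigma\setminus\{x_0\}$, and is compatible with the trivializations along $\fn_i-x_0$.
\item[(b)] All the $\det s_i$ have the same divisor $D$.
\end{enumerate}
For fixed $\cE'$, this is a torsor of bases at $x_0$ over an open subset of $\Quot^e(\cE'_e)$. So $\cM_e$ is smooth over $\cZ_e$.

Let $I_e$ be the scheme of pairs of points of $Y$ with the same zero, together with a point $s$ of $\cM_e$ which commutes with the maps $t$. It is a scheme of isogenies, finite \'etale over $Y$. At a place $v\ne\infty_i$, the map $s_i$ induces a map between the lattices of Frobenius invariants in the completions, and hence a matrix $g_{i,v}$ over $\cO_v$. At $x_0$ its reduction is $s_i(x_0)$. We also write $\Phi$ for the trace function of $\Phi$, viewed as a function on integral matrices at $x_0$.

Let $\sH_e$ be the image in $Y\times_UY$ of the fundamental cycle of $I_e$, weighted by the locally constant function $\varphi(\mathrm{Coker}\,s)\,\Phi(g_{1,x_0})$. In adelic terms, $\sum_e\sH_ez^e$ is the Hecke correspondence attached to
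\begin{equation}\label{eq:hecke}
\Bigl(\sum_e\Phi(g_1)\varphi_{x_0,e}(g)\,z^e\Bigr)\prod_{v\notin\Sigma}\Bigl(\sum_e\varphi_{v,e}(g)\,z^{e\deg v}\Bigr),
\end{equation}
with the unit of the Hecke algebra at the remaining places.

\begin{prop}\label{prop:relation}
For all sufficiently large $d$, we have
\[
\sum_{j=0}^d(\id\times F^j)^*\,\sH_{d-j}=0\qquad\text{in }\CH_{r+1}(Y\times Y)\otimes\Lambda,
\]
where the product $Y\times Y$ is taken over $\F_q$.
\end{prop}

Put $\cM=\cM_d$ and $\cK=\cF_\cM\otimes\Phi$, where $\Phi$ is pulled back by $s_1(x_0)$. Take a geometric fibre of $\cM\to\cN\times\cN$ and fix the restriction of $s$ to $\fm=\Sigma\setminus\{x_0\}$. By Lemma~\ref{lem:pull} we are then in the situation of Proposition~\ref{prop:vanish}. Therefore
\begin{equation}\label{eq:zero}
\text{the direct image with compact support of $\cK$ on $\cN\times\cN$ is zero.}
\end{equation}

All tuples of maps of chains $s$ form a vector bundle over $\cN\times\cN$. Let $\ol\cM$ be the closure of $\cM$ in its projective completion, with homogeneous coordinates $[s:\lambda]$. The complement of $\cM$ in $\ol\cM$ is the closed subscheme
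\[
Z=\Bigl\{\lambda\prod_i(\det s_i)(\infty_i)=0\Bigr\}.
\]
If $r=2$, then on $\ol\cM$ we have $\det s_1=0$ if and only if $\det s_2=0$. To see this, take a point of $\Sigma$ other than $x_0$, $\infty_1$ and $\infty_2$. The two line bundles of which the $\det s_i$ are sections are trivialized there. They are isomorphic as trivialized bundles over a closed subscheme of $\cN\times\cN$, by a unique isomorphism. This isomorphism carries $\det s_1$ to $\det s_2$ on $\cM$, and hence on $\ol\cM$.

Let $\ol\cC$ classify two points $(\cE^+,\cE^-,x,t)$ and $(\cE'^+,\cE'^-,y,t')$ of $\cH$, together with a point $[s^+:s^-:\lambda]$ such that
\[
s^+\circ t=t'\circ s^-
\]
and $[s^\pm:\lambda]$ is a point of $\ol\cM$ over $(\cE^\pm,\cE'^\pm)$. The equation shows that $s^+=0$ if and only if $s^-=0$. So $\ol\cC$ is proper over $\cH\times\cH$, and we have two morphisms $c^\pm:\ol\cC\to\ol\cM$. As $t$ and $t'$ are isomorphisms along $\Sigma$, the preimages of $Z$ under $c^+$ and $c^-$ are the same subscheme. Let $\cC$ be its complement. On $\cC$ the divisors of $s^\pm$ satisfy
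\[
D^++x=D^-+y.
\]
Let $\cC^\circ\subset\cC$ be the open subset where $x$ and $y$ both have multiplicity one in this divisor. Let $\ol\cK$ be the extension of $\cK$ by zero to $\ol\cM$.

\begin{lem}\label{lem:corr}
On $\cC^\circ$ the maps $c^\pm$ are smooth of relative dimension $r+1$, and there is a canonical isomorphism $c^{+*}\cK\cong c^{-*}\cK$. There is a morphism
\[
u:(Fc^+)^*\ol\cK\langle r+1\rangle\to c^{-!}\ol\cK
\]
on $\ol\cC$ whose realization on $\cC^\circ$ is the composite of this isomorphism with the Frobenius structure of $\cK$.
\end{lem}
\begin{proof}
Start from $s^-$. The choice of $t'$ is smooth of relative dimension $r+1$. The choice of a simple point $x\in U$ of $D^-+y$ is \'etale. These choices determine $t$ and $s^+$, since $\cE^+$ is, up to the shift of index, the preimage of the part at $x$ of the cokernel of $t's^-$. The requirement $\cE^+\in\cN$ is open. So $c^-$ is smooth on $\cC^\circ$, and the argument for $c^+$ is symmetric.

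Hence $c^{+*}\cF_\cM$ and $c^{-*}\cF_\cM$ are intersection motives on $\cC^\circ$. By Lemma~\ref{lem:IC} they are canonically isomorphic. By purity this gives a morphism
\[
c^{+*}\cF_\cM\langle r+1\rangle\to c^{-!}\cF_\cM
\]
on $\cC^\circ$. It extends to $\cC$ by Lemma~\ref{lem:extend}. As $s_1^+(x_0)=s_1^-(x_0)$, we may tensor it with $\Phi$.

The motive $\cK$ is a summand of $f_*\Lambda$ for a proper map $f$ defined over $\F_q$. The base change morphism $F^*f_*\Lambda\to f_*\Lambda$ therefore induces a morphism $F^*\cK\to\cK$ which realizes the Frobenius structure. We compose with it and extend by zero. The extension is possible because $\cC=(c^+)^{-1}\cM=(c^-)^{-1}\cM$.
\end{proof}

Let $\Fix\subset\ol\cC$ be the scheme of fixed points of $(Fc^+,c^-)$. It is proper over $Y\times Y$, which is the scheme of fixed points of the corresponding correspondence $\cH\times\cH$ on $\cN\times\cN$.

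\begin{lem}\label{lem:fix}
The scheme $\Fix$ is quasi-finite over the second factor $Y$. The scheme $\Fix\cap\cC$ is contained in $\cC^\circ$. Up to nilpotents, it is the disjoint union of the schemes $(\id\times F^j)^{-1}I_{d-j}$ for $0\le j\le d$.
\end{lem}
\begin{proof}
Take a geometric point of $\Fix$. After scaling, it is given by a nonzero tuple $s:\cE\to\cE'$ with $s\circ t=t'\circ{}^\tau\! s$, where $\tau$ denotes the Frobenius twist.

A nonzero $s_i$ is injective. Otherwise its kernel would be a chain of line bundles stable under $t$. Since $t$ is an isomorphism at $\infty_i$, all steps of that chain would have the same length, whereas two consecutive steps have total length one. By the remark on determinants above, all the $s_i$ are therefore injective, and they have a common divisor $D$ of degree $d$. It satisfies $D+x=F(D)+y$.

If $x=y$, then $D$ is rational over $\F_q$. If $x\ne y$, then $t$ is an isomorphism at $y$, so $s$ factors through $t'$. This gives a map of the same kind from $\cE$ to ${}^\tau\cE'$, whose zero is $F(y)$, with divisor $D-y$. By induction there is an integer $j\le d$ such that
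\[
x=F^j(y),\qquad D=\fa+y+F(y)+\dots+F^{j-1}(y),
\]
with $\fa$ rational over $\F_q$, and such that $s$ is the composite of an isogeny $s_0:\cE\to{}^{\tau^j}\cE'$ with divisor $\fa$ and of $j$ twists of $t'$.

By the definition of $U$, the points $y,\dots,F^j(y)$ are distinct and lie outside $\fa$, and $j$ is unique. A Drinfeld module receives only finitely many isogenies of bounded degree prime to its characteristic. This proves the first claim. A fixed point in $\cC$ lies in $\cC^\circ$ by the formula for $D$, and $s\in\cM_d$ if and only if $s_0\in\cM_{d-j}$. Thus composing with the twists of $t'$ gives a proper monomorphism from the stated disjoint union to $\Fix\cap\cC$, and it is surjective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relation}]
By \eqref{eq:zero} and the compatibility of traces with proper pushforward, the trace of $u$ has image zero in $\CH_{r+1}(Y\times Y)\otimes\Lambda$. By Lemma~\ref{lem:fix}, this trace is a linear combination of the components of $\Fix$ of dimension $r+1$. Those lying over $Z$ have coefficient zero by Lemma~\ref{lem:local}(1).

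Let $\beta$ be a general point of a component of $(\id\times F^j)^{-1}I_{d-j}$, and let $s_0$ and $\fa$ be as in the last proof. Lemma~\ref{lem:local}(2) applies at $\beta$. To compute the trace on the stalk, pass to the \'etale $\cM$-scheme which parametrizes decompositions of $D$ into two disjoint divisors, of degrees $d-j$ and $j$. Taking the first part of the cokernels gives a smooth map from it to $\cZ_{d-j}$, defined over $\F_q$. So $\cF_\cM$ realizes there to the pullback of the intersection complex of $\cZ_{d-j}$.

We lift $c^\pm(\beta)$ by taking $\fa$ as the first part. Near $\beta$, the map $t'$ identifies the first parts of the cokernels of $s^-$ and $s^+$. By uniqueness, this identification induces the canonical isomorphism of Lemma~\ref{lem:corr}. At $\beta$ it is the descent datum that makes $\mathrm{Coker}\,s_0$ an $\F_q$-point of $\cZ_{d-j}$. Also $s_1(x_0)$ is the corresponding matrix for $s_0$. Hence the coefficient is $\varphi(\mathrm{Coker}\,s_0)\Phi(g_{1,x_0})$, which is the weight used to define $\sH_{d-j}$.

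Finally, $(\id\times F^j)^{-1}I_{d-j}$ is \'etale over $Y$, hence reduced. The proposition follows.
\end{proof}

\section{Proof of Theorem 1.1}

We first compute the factor at $x_0$ in \eqref{eq:hecke}. Let $\cO$ be the completed local ring at $x_0$, with uniformizer $\varpi$. Let $\pi$ be an irreducible generic unramified representation of $\GL_2(k_{x_0})$ with trivial central character and Hecke eigenvalue $a$. Let $\Phi_e$ be the operator on $\pi$ given by the restriction of $\Phi$ to the matrices whose determinant has valuation $e$.

\begin{lem}\label{lem:kirillov}
The operator $\Phi_0$ is nonzero. If $r=1$, then $\Phi_e=0$ for $e>0$. If $r=2$, then $\Phi_e=b_e\Phi_0$, where
\[
\sum_eb_ez^e=\frac{1-aqz+q^3z^2}{1-az+qz^2}.
\]
\end{lem}
\begin{proof}
Let $n(b)$ be the upper unipotent matrix with entry $b$. We use a Kirillov model in which $n(b)$ acts by multiplication by a character of $by$ whose restriction to $\cO$ is $\psi^{-1}$. The operator $\epsilon=\int_\cO\psi(b)\pi(n(b))\,db$ is then multiplication by the characteristic function of $1+\varpi\cO$. If $r=1$, the function $\Phi$ is supported on $\GL_2(\cO)$. Moreover $\Phi_0$ is a multiple of $\epsilon$ on the vectors of level $\varpi$, among which $\epsilon$ has a nonzero fixed vector.

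Let $r=2$. Put $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $h=\diag(1,\varpi)$. A matrix with $g_{11}\equiv1$ is uniquely a product $\sigma n(c)\sigma\cdot\diag(\alpha,\delta)\cdot n(b)$ with $\alpha\equiv1$, $b\equiv g_{12}$ and $c\equiv g_{21}$. The Haar measure of the part with $\delta\in\varpi^e\cO^\times$ is proportional to $q^e$. Hence, up to a nonzero constant independent of $e$,
\[
\Phi_ef=q^e\Bigl(\int_{1+\varpi\cO}f\Bigr)\,\sigma\epsilon\sigma h^e\,1_{\cO^\times}.
\]
Since $\sigma h^e=h^{-e}\sigma$, we have $\epsilon\sigma h^e1_{\cO^\times}=(\sigma1_{\cO^\times})(\varpi^e)\cdot1_{1+\varpi\cO}$.

Write an $\cO^\times$-invariant function $f$ as the series $\sum f(\varpi^m)\zeta^m$. Then $h$ acts as multiplication by $\zeta$, and the spherical vector is
\[
f_0=\zeta/(1-a\zeta/q+\zeta^2/q).
\]
Thus $1_{\cO^\times}=(h^{-1}-a/q+h/q)f_0$. As $\sigma f_0=f_0$, we obtain
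\[
\sigma1_{\cO^\times}=(h-a/q+h^{-1}/q)f_0=\frac{1}{q}\cdot\frac{1-a\zeta+q\zeta^2}{1-a\zeta/q+\zeta^2/q}.
\]
Putting $\zeta=qz$ gives the claim.
\end{proof}

Other conventions for the Hecke action replace $g$ by its transpose or its inverse. This does not affect the lemma, because $g\mapsto{}^tg^{-1}$ is inner modulo the centre.

For a smooth $\F_q$-scheme $X^\circ$ and $Q\in\Q[z]$, we say that \emph{$Q(F)=0$ on $X^\circ$} if $Q((\id\times F)^*)$ kills the class of the diagonal in $\CH^*(X^\circ\times X^\circ)\otimes\Q$.

\begin{prop}\label{prop:poly}
Let $E_i$ $(1\le i\le r)$ be semistable elliptic curves over $k$, with split multiplicative reduction at rational points $\infty_i$. If $r=2$, assume that $E_1=E_2$ or that $E_1$ and $E_2$ are not isogenous over $\ol k$. After a finite extension of $\F_q$, there are dense open subsets $E_i^\circ\subset E_i$, a smooth model $X^\circ$ of their product over an open subset of $C$, and a nonzero polynomial $Q$, such that $Q(F)=0$ on $X^\circ$ and the following holds.
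\begin{enumerate}
\item If $r=1$, all roots of $Q$ have absolute value at most $q$.
\item If $r=2$, then $Q(q^m)\ne0$ for every integer $m\ge2$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a place $x_0$ where the $E_i$ have good ordinary reduction, and let $a_i$ be the traces of Frobenius there. If $E_1\ne E_2$, the isogeny theorem \cite{MB} and Chebotarev's theorem allow us to choose $x_0$ with $a_1\ne a_2$. Extend $\F_q$ to the residue field of $x_0$, so that $x_0$ may be taken rational. If $E_1=E_2$, extend it further so that $a_1\equiv1\pmod p$. Take $\Sigma$ as in Section~4 and containing all places of bad reduction.

Let $\ol Y_i$ be the smooth completion of the generic fibre of $Y_i$, and let $J_i$ be its Jacobian. We use the modularity theorem of Deligne, Drinfeld and Zarhin (\cite{Drinfeld}; see \cite[\S8]{GR}). It gives a cuspidal representation $\pi_i$, with trivial central character and with the traces of Frobenius of $E_i$ as Hecke eigenvalues, such that $\Hom_k(J_i,E_i)\otimes\ol\Q$ is the Hecke module of vectors of level $\fn_i$ in the part of $\pi_i$ away from $\infty_i$.

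The homomorphisms $J_i\to E_i$ are spanned rationally by those induced by morphisms $\ol Y_i\to E_i$. For two such morphisms $f_i,f_i'$ and a Hecke correspondence $H$, the divisor $(f_i\times f_i')_*H$ on $E_i\times E_i$ is equivalent, modulo divisors pulled back from the factors, to a multiple of the diagonal. This is because $\End(E_i)=\Z$. The multiple is the matrix coefficient of $H$ for the Rosati pairing, which is nondegenerate.

Let $V_i=H^1(E_{i,\ol k},\Q_\ell)$. By \eqref{eq:satake}, \eqref{eq:hecke} and Lemma~\ref{lem:kirillov}, the series $\sum\sH_ez^e$ acts on $\bigotimes_i\pi_i$ as $P(z)\sH_0$, where $\sH_0\ne0$ and $P$ is as follows. If $r=1$, then $P$ is the $L$-function of $V_1$ on $C\setminus\Sigma$. If $r=2$, let $\sum\lambda_ez^e=(1-a_2z+qz^2)^{-1}$, and let $b_e$ be as in Lemma~\ref{lem:kirillov} for $a=a_1$. Then the factor of $P$ at $x_0$ is $\sum b_e\lambda_ez^e$. Expanding $\lambda_e$ in the roots of $z^2-a_2z+q$, we find that this factor is the Euler factor of $V_1\otimes V_2$ multiplied by
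\[
R(z)=1-qa_1a_2z+(q^2a_1^2+q^3a_2^2-q^2-q^4)z^2-q^4a_1a_2z^3+q^6z^4.
\]
So $P(z)=R(z)L(z)$, where $L$ is the $L$-function of $V_1\otimes V_2$ on $(C\setminus\Sigma)\cup\{x_0\}$.

By Igusa's theorem the $V_i$ are geometrically absolutely irreducible. We use Deligne's bounds \cite{Deligne}. If $r=1$, then $P$ is a polynomial whose inverse roots have absolute value at most $q$. If $r=2$, the inverse roots of $L$ have absolute value at most $q^{3/2}$. The function $L$ is a polynomial if $E_1\neq E_2$, by the isogeny theorem. If $E_1=E_2$, its only pole is a simple one at $q^{-2}$.

For $m\ge3$ we have $R(q^{-m})\ne0$, since the last term has strictly the smallest $p$-adic valuation. For $m=2$ we have
\[
R(q^{-2})=q^{-2}(a_1-a_2)(a_1-qa_2).
\]
This is nonzero if $E_1\ne E_2$, because $p\nmid a_1$. If $E_1=E_2$, then
\[
R(z)=(1-qz)(1-q^2z)\bigl((1+qz)(1+q^2z)-qa_1^2z\bigr).
\]
The last factor has the value $(2q+2-a_1^2)/q$ at $q^{-2}$, which is nonzero because $a_1\equiv1\pmod p$. So the zero of $R$ at $q^{-2}$ is simple and cancels the pole of $L$. In all cases with $r=2$, therefore, $P$ is a polynomial and $P(q^{-m})\ne0$ for $m\ge2$.

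Write $P=\sum c_ez^e$, and take $d\ge\deg P$ so large that Proposition~\ref{prop:relation} holds. Choose $f=\prod f_i$ and $f'=\prod f_i'$ for which the matrix coefficient $\gamma$ of $\sH_0$ is nonzero. Remove from $E_i$ the images of the cusps and the finitely many points that occur in the divisors pulled back from the factors above. Then shrink $U$. We obtain $X^\circ$ such that the preimages of $X^\circ$ under $f$ and $f'$ are open subsets of $Y$ finite over $X^\circ$, and
\[
(f\times f')_*\sH_e=\gamma c_e[\Delta]\qquad(0\le e\le d)
\]
in the Chow group of $X^\circ\times X^\circ$.

The pushforward $(f\times f')_*$ commutes with $(\id\times F)_*$, and hence with $(\id\times F)^*$, which is $q^{r+1}$ times its inverse. Applying it to Proposition~\ref{prop:relation}, we obtain $Q(F)=0$ on $X^\circ$ for $Q(z)=z^dP(1/z)$.
\end{proof}

\begin{lem}\label{lem:soule}
Let $X$ be a smooth projective variety of dimension at most three over $\F_q$. Suppose that $Q(F)=0$ on a dense open subset $X^\circ$, with $Q(q^m)\ne0$ for all $m\ge2$. Then Beilinson's conjecture holds for $X$. Parshin's conjecture holds for $X$ if it holds for resolutions of the components of $X\setminus X^\circ$.
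\end{lem}
\begin{proof}
We follow the argument of \cite{Soule}. The pullback by $F$ acts on $H^i_M(X,\Q(m))$ as $q^m$. By the localization sequence, the correspondence $Q(F)$ on $X$ is a sum of cycles supported on $D\times X$ or $X\times D$, where $D$ runs over the components of $X\setminus X^\circ$. These cycles lift rationally to a resolution $\wt D$ of $D$. So multiplication by $Q(q^m)$ on $H^i_M(X,\Q(m))$ is a sum of maps induced by correspondences which factor through groups $H^{i-2c}_M(\wt D,\Q(m-c))$.

Under the stated hypothesis these groups vanish for $i\ne2m$. This gives Parshin's conjecture for $m\ge2$, and it is clear for $m\le1$ because $\cO(X)^\times$ is finite.

Over a finite field, numerically trivial divisors and zero-cycles are torsion. Hence Beilinson's conjecture holds for $\wt D$, and for $X$ in codimension at most one. Correspondences preserve numerical triviality, so the same factorization proves it for $X$ in codimension $m\ge2$.
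\end{proof}

\begin{lem}\label{lem:dominate}
Let $X'\dashrightarrow X$ be a dominant rational map between smooth projective varieties of the same dimension, at most three, over finite fields. If Parshin's conjecture or Beilinson's conjecture holds for $X'$, then it holds for $X$.
\end{lem}
\begin{proof}
A sequence of blow-ups $X''\to X'$ with smooth centres resolves the indeterminacy \cite[I, \S4]{CP}. Both conjectures hold for points and curves \cite{Harder}, so they pass to $X''$ by the blow-up formula. The rational motive of $X$ is a summand of that of $X''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with two remarks. First, if $\Gamma$ is a smooth projective curve over $\F_q$ and $Q$ is the characteristic polynomial of Frobenius on its Jacobian, then $Q(F)$ is equivalent to a sum of fibres of $\Gamma\times\Gamma$. So $Q(F)=0$ on an open subset of $\Gamma$, and the roots of $Q$ have absolute value $q^{1/2}$.

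Second, suppose that $Q_1(F)=0$ on $X_1^\circ$ and $Q_2(F)=0$ on $X_2^\circ$. The two partial Frobenius morphisms commute, and their composite is $F$. So $Q(F)=0$ on $X_1^\circ\times X_2^\circ$ for a polynomial $Q$ whose roots are the products of a root of $Q_1$ and a root of $Q_2$.

By Lemma~\ref{lem:dominate} we may replace $k$ by any finite extension and an elliptic curve by an isogenous one. An isotrivial curve then becomes constant, and a non-isotrivial curve of genus one becomes an elliptic curve as in Proposition~\ref{prop:poly}. The two remarks, Proposition~\ref{prop:poly}(1) and Lemmas~\ref{lem:soule} and~\ref{lem:dominate} now give Parshin's conjecture for all surfaces which, after a finite extension, are birational to a product of two curves or to an elliptic surface.

Take the constant model or the minimal semistable model of each $X_i$ over $C$. The fibre product of the two models has only ordinary double points, which lie at the pairs of nodes of fibres. Blowing them up gives a smooth projective threefold $X'$, with quadrics as exceptional divisors.

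After a constant field extension, there is an open subset $X^\circ\subset X'$, a model of a product of open subsets of $X_1$ and $X_2$, on which $Q(F)=0$ for a polynomial with $Q(q^m)\ne0$ for all $m\ge2$. If neither curve is constant, this is Proposition~\ref{prop:poly}(2). Otherwise it follows from the two remarks and Proposition~\ref{prop:poly}(1), with all roots of absolute value at most $q^{3/2}$.

Each two-dimensional component of $X'\setminus X^\circ$ is one of the surfaces just treated. Indeed, a vertical component is geometrically birational to a product of two curves, and a horizontal one is a model of $X_1$ or $X_2$ over a finite extension of $k$. By Lemma~\ref{lem:soule} both conjectures hold for $X'$, and by Lemma~\ref{lem:dominate} they hold for $X$.

The group $\CH^1(X)$ is finitely generated, and so is $\CH^3(X)$ by \cite{KS}. The torsion subgroup of $\CH^2(X)$ is finite by \cite[Th\'eor\`eme 1]{CSS}. By Beilinson's conjecture, the quotient by this subgroup embeds in $\Hom(\CH^1(X),\Z)$. So $\CH^2(X)$ is finitely generated.
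\end{proof}

\section{Zero-cycles and negative weights}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
(1) By \cite{CP}, the surface $S$ is the generic fibre of a morphism $X\to C$ from a smooth projective threefold, and Theorem~\ref{thm:main} applies to $X$. The group $\CH_0(S)$ is the quotient of $\CH^2(X)$ by the classes of vertical curves. Hence it is finitely generated. By Beilinson's conjecture, the dual of $\CH_0(S)\otimes\Q$ is the space $N$ of classes in $\Pic(X)\otimes\Q$ orthogonal to all vertical curves.

A class in $N$ is numerically trivial on the smooth fibres, so it restricts to an element of $\Pic^0_S(k)\otimes\Q$. If this element is zero, the class is vertical. It is then a rational combination of fibres, by Zariski's lemma. The fibres span a line, because $\Pic(C)\otimes\Q=\Q$. Therefore
\[
\dim\CH_0(S)\otimes\Q\le1+\mathrm{rank}\,\Pic^0_S(k)=1+\mathrm{rank}\,\mathrm{Alb}_S(k).
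\]
The degree and the Albanese map are surjective after tensoring with $\Q$. So $T(S)$ is torsion, and hence finite.

(2) The kernel of $T(A)\to T(A_{\ol k})$ is torsion, and $T(A_{\ol k})$ is torsion free by Roitman's theorem \cite{Milne}. It suffices to show that $T(A_{\ol k})$ is torsion. We work over $\ol k$.

Let $I$ be the ideal of classes of degree zero in the ring $\CH_0(A)$ with the Pontryagin product. Then $T(A)=I^2$. By hypothesis there are maps $X_i\to A$ from finitely many curves, each elliptic or constant and each with a point $o_i$ mapping to $0$, whose images generate the group $A(\ol k)$. So $I$ is generated as an ideal by the images of the classes $[P]-[o_i]$ with $P\in X_i(\ol k)$. Thus $I^2$ is generated as an ideal by the images under the sum maps $X_i\times X_j\to A$ of the classes
\[
([P]-[o_i])\times([P']-[o_j])\in T(X_i\times X_j).
\]
Each of these is defined over a finite extension of $k$, and is torsion by (1).
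\end{proof}

The reduction to products of two curves in this proof is the same as the one used in \cite{GL}. Finally we return to the groups $H^\BM_i(X,\Z(j))=\CH_j(X,i-2j)$ of \cite{KY}.

\begin{cor}\label{cor:BM}
Let $X$ be as in Theorem~\ref{thm:main}, and let $j\le-1$. For every $i$, the group $H^\BM_i(X,\Z(j))$ is finite and isomorphic to
\[
\bigoplus_{\ell\ne p}H^{5-i}_{\mathrm{et}}(X,\Q_\ell/\Z_\ell(3-j)).
\]
It is zero for $i\le-2$, and the pushforward $H^\BM_{-1}(X,\Z(j))\to H^\BM_{-1}(\Spec\cO(X),\Z(j))$ is an isomorphism.
\end{cor}
\begin{proof}
Put $m=3-j\ge4$. By Theorem~\ref{thm:main}, all the groups $H^*_M(X,\Q(m))$ vanish. So the group in question is $H^{5-i}_M(X,\Q/\Z(m))$. Its $p$-part is zero by \cite{GeLe1}, because $m>\dim X$. Its $\ell$-part is \'etale cohomology by the theorem of Rost and Voevodsky and \cite{GeLe2}, because the function field has cohomological dimension $4\le m$. The sum is finite by \cite[Th\'eor\`eme 2]{CSS}.

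We may assume that $\cO(X)=\F_q$. The groups $H^5$ and $H^6$ of $X_{\ol\F_q}$ with coefficients in $\Q_\ell/\Z_\ell(m)$ are divisible of nonzero weight, so their Frobenius coinvariants vanish. By the Hochschild--Serre spectral sequence, our group is zero for $i\le-2$ and has order $q^{-j}-1$ for $i=-1$. The target of the pushforward has the same order. The pushforward is surjective, since its composite with the pushforward from a closed point is surjective \cite[Lemmas 2.5 and 2.7]{KY}.
\end{proof}

\end{document}
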